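# Extensive spatio-temporal chaos in a model of Rayleigh-Bénard convection

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the two-dimensional Swift-Hohenberg equation with mean flow has spatio-temporal chaos: in a large periodic cell, its topological entropy lies between two positive multiples of the area. The upper bound holds at every Rayleigh number. The lower bound holds just below onset for every nonzero non-Boussinesq coefficient, and in a window above onset in the Boussinesq case. It holds for almost all parameters in these ranges, including arbitrarily large Prandtl numbers and arbitrarily weak mean flow. The chaotic states that we construct are unstable arrays of rotating clusters of spots.

---

Spiral defect chaos [1] is a standard example of disorder in both space and time. Xi, Gunton and Viñals [2] reproduced it in simulations of a Swift-Hohenberg equation coupled to a mean flow, and associated it with low Prandtl number and large aspect ratio. Simulations of the Boussinesq equations later indicated that the state is extensively chaotic [3] and requires mean flow [4]. In the model itself, Schmitz, Pesch and Zimmermann [5] found the spiral state to be transient at the parameters of [2]. Karimi, Huang and Paul [6] measured a positive Lyapunov exponent, and found lasting spiral chaos when the mean flow is stronger. All this evidence is numerical. Space-time chaos has been proved for a one-dimensional Swift-Hohenberg equation forced periodically in space and time [7], and for a one-dimensional Ginzburg-Landau equation with broken phase symmetry [8]. For a forced two-dimensional fluid, chaos has been proved in a box of fixed size [9]. We know of no proof of chaotic dynamics for the model of [2]. Here we prove that this autonomous, homogeneous and isotropic model is extensively chaotic.

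A positive Lyapunov exponent does not separate spatio-temporal chaos from the chaos of a few modes, and a short correlation length does not separate it from frozen disorder. We therefore use the criterion of extensivity [10]. Let $h(L)$ be the topological entropy per unit time on the global attractor in a cell of side $L$. The chaos is extensive if $h(L)$ is comparable to $L^2$. Transients do not contribute to $h(L)$.

The model is

$$\partial_t\psi+g_mU\cdot\nabla\psi=[\epsilon-(1+\Delta)^2]\psi-g_2\psi^2-\psi^3,\tag{1}$$

$$[\partial_t-Pr(\Delta-c^2)]\Delta\zeta=[\nabla\Delta\psi\times\nabla\psi]\cdot\hat e_z,\qquad U=(\partial_y\zeta,-\partial_x\zeta),\tag{2}$$

with $g_m,Pr,c^2>0$. Our $\epsilon$ is the $\epsilon'$ of [2]. As in [6], the cell is a periodic square. If $P$ is the projection onto divergence-free fields, (2) reads

$$\partial_tU=Pr(\Delta-c^2)U-P\operatorname{div}(\nabla\psi\otimes\nabla\psi),\tag{3}$$

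where $U$ has mean zero and $P\operatorname{div}(\nabla\psi\otimes\nabla\psi)=P(\Delta\psi\nabla\psi)$.

**Theorem.**

*(i) For all parameters, $h(L)$ and the fractal dimension of the attractor are at most $CL^2$ for $L\ge1$.*

*(ii) For every $g_2\neq0$ there are $\epsilon_0>0$ and an open set of full measure of parameters*

$$(\epsilon,g_m,Pr,c^2)\in(-\epsilon_0,0)\times(0,\infty)^3$$

*at which $h(L)\ge C^{-1}L^2$ for all large $L$.*

*(iii) The same holds for $g_2=0$, with $(-\epsilon_0,0)$ replaced by $(\tfrac32,\tfrac32+\epsilon_0)$.*

Throughout, $C$ and $c_1$ denote positive constants that may depend on the parameters but not on $L$.

The proof of (ii) describes the chaos explicitly. The cell is divided into squares of bounded size, each holding a cluster of spots. At regularly spaced times each cluster takes one of two kinds of shape, and these choices can be prescribed independently in every square and at every such time.

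The use of a grid of chaotic bound states, held in place by the choice of their symbolic sequences, is due to Turaev and Zelik [8]. The reduction to equations for spot positions follows the approach of [7], and the spot is that of Lloyd and Sandstede [11]. The new mechanism is that two bound spots exert a force dipole on the mean flow. A cluster therefore moves like a linkage stirred by its own bonds. One published result that we quote [12] has a computer-assisted proof.

**The upper bound.** Test (1) with $\psi$, and test (1), (3) with $(-\Delta\psi,g_mU)$. The coupling terms cancel, and

$$\tfrac{d}{dt}\|\psi\|^2+c_1\|\psi\|_{H^2}^2\le CL^2,$$

$$\tfrac{d}{dt}\big(\|\nabla\psi\|^2+g_m\|U\|^2\big)+c_1\big(\|\nabla\Delta\psi\|^2+\|\psi\nabla\psi\|^2+\|U\|_{H^1}^2\big)\le C\|\nabla\psi\|^2 .$$

With parabolic smoothing, these give a compact attractor in $H^1\times L^2$ in the usual way [13]. They also bound the time average of $\|W\|^2$ by $CL^2$, where $W=|\nabla\psi|+|\Delta\psi|+|\psi\nabla\psi|+|\nabla U|$.

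Measure a perturbation $(v,V)$ by the $L^2$ norm of $\phi=(v,\nabla v,\sqrt{g_m}V)$. In the quadratic form of the linearized equations, the two terms $\int\Delta v\,V\cdot\nabla\psi$ cancel. The form is then at most $-c_1\|\nabla\phi\|^2+C\int(1+W)|\phi|^2$.

For orthonormal $\phi_1,\dots,\phi_n$ put $\varrho=\sum|\phi_i|^2$. The Cauchy-Schwarz and Lieb-Thirring inequalities [13] give

$$n^2/L^2\le\int\varrho^2\le C\Big(n+\sum\|\nabla\phi_i\|^2\Big).$$

The time-averaged trace on $n$-dimensional subspaces is therefore at most $CL^2-c_1n^2/L^2$. This bounds the dimension by $CL^2$ [13]. It also bounds the sum of the positive Lyapunov exponents of any ergodic measure by $CL^2$. That sum bounds the entropy of the measure [14], so the variational principle proves (i).

**A single spot.** From now on we write

$$\epsilon=-\mu^2,\qquad S=(1+\Delta)^2+\mu^2,\qquad k=\sqrt{1+i\mu}=k_r+i\kappa,\quad \kappa>0 .$$

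We allow $g_2$ to be an analytic function of $\mu$ with $g_2(0)\ne0$. Points of the plane are written $z=re^{i\theta}$. Functions $v(r)e^{im\theta}$ form *mode $m$*, on which $\Delta$ acts as $\Delta_m$.

**Lemma 1.** *For $0<\mu<\mu_0$ there is an analytic family of nonzero radial solutions $Q\in H^4(\mathbb R^2)$ of $SQ=-g_2Q^2-Q^3$. The operator $\mathcal L_0=-S-2g_2Q-3Q^2$ is invertible in mode $0$. Except for countably many $\mu$, its kernel in each mode has dimension at most one.*

*Proof.* Put $Q=-\mu u/g_2$, so that $\mu^{-1}Su=u^2-\mu g_2^{-2}u^3$. In a fixed mode $m$ write

$$u=e^{im\theta}\int_0^\infty a(\rho)J_m(\rho r)\rho\,d\rho,\qquad \|u\|_*^2=\mu^{-1}\langle Su,u\rangle=2\pi\int|a|^2\,\frac{(1-\rho^2)^2+\mu^2}{\mu}\,\rho\,d\rho .$$

Let $I=[0.9,1.1]$ and $j(u)=\int_Ia\rho\,d\rho$. As $\mu\to0$, the norm of $j$ tends to $\frac12$. By Cauchy-Schwarz, the part of $\int_I|a|\rho\,d\rho$ outside any neighborhood of $\rho=1$ is $o(\|u\|_*)$.

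Split $u=u'+u''$ according to whether $\rho\in I$. Then $\|u''\|_{H^2}\le C\mu^{1/2}\|u\|_*$ and $\|u'\|_2\le\mu^{-1/2}\|u\|_*$. Also $\|u'\|_5\le C_m\|u\|_*$, because $J_m\in L^5(\mathbb R^2)$. Interpolation gives $\|u\|_4\le C_m\mu^{-1/12}\|u\|_*$.

In the weak form of the equation, the cubic term is thus $O(\mu^{2/3})$, and quadratic terms with a doubly primed factor are $O(\mu^{1/3})$. For the remaining term we use the classical integral

$$\int_0^\infty J_0(\rho_1r)J_m(\rho_2r)J_m(\rho_3r)\,r\,dr=\frac{\cos m\varphi}{\pi\rho_2\rho_3\sin\varphi},$$

where $\varphi$ is the angle opposite $\rho_1$ in the triangle with sides $\rho_1,\rho_2,\rho_3$. It is continuous on $I^3$. Hence, for $u$ radial and $v,w$ in mode $m$,

$$\int uv\bar w=\frac4{\sqrt3}\cos\frac{m\pi}3\;j(u)j(v)\overline{j(w)}+o(1)\|u\|_*\|v\|_*\|w\|_* .$$

Let $e$ be the radial unit vector that maximizes $j$. The equation becomes $u=(2\sqrt3)^{-1}\langle u,e\rangle_*^2\,e+o(1)$, with the error small in $C^1$ on bounded sets. It has a locally unique solution $u=2\sqrt3e+o(1)$, whose linearization $1-2e\otimes e+o(1)$ is invertible. The implicit function theorem gives analyticity in $\mu$.

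In mode $m$ the linearization is the identity plus an operator of rank one plus $o(1)$. Its kernel therefore has dimension at most one for $\mu<\mu(m)$. The kernel dimension of an analytic Fredholm family is minimal off a discrete set, which completes the proof. ∎

We also need the tails. The symbol of $S$ has no zeros in a complex strip, so $Q$ and the elements of $\ker\mathcal L_0$ decay exponentially. Let $v\ne0$ be the real radial profile of any of these, in mode $m$. Then $Sv=av$ with $a(r)$ exponentially small. The function $\tilde v=v+i\mu^{-1}(1+\Delta_m)v$ satisfies $(\Delta_m+k^2)\tilde v=i\mu^{-1}a\operatorname{Re}\tilde v$. Asymptotic integration of this ordinary differential equation gives

$$\tilde v=\alpha_vH_m(kr)\big(1+O(e^{-c_1r})\big),\qquad\alpha_v\neq0,\tag{4}$$

and likewise for derivatives. Here $H_m$ is the Hankel function of the first kind. Since $(\Delta+k^2)^{-1}$ has kernel $-\frac i4H_0(kr)$, the amplitude of $Q$ is

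$$\alpha=\frac1{4\mu}\int SQ\;e^{ik\,n\cdot z}\,dz\qquad(|n|=1).\tag{5}$$

Write the right side of the system (1), (3) as $A+\mathcal N$, where $A=\operatorname{diag}(-S,Pr(\Delta-c^2))$ and $\mathcal N$ is the nonlinear part. We use the spaces of bounded Hölder functions on the plane

$$X=C^{5/2}\times C^{3/2},\qquad Y=C^{3/2}\times C^{1/2},$$

with divergence-free second component. The operator $P\operatorname{div}$ has order one, and its kernel is $O(|z|^{-3})$ at infinity. So $\mathcal N:X\to Y$ is a bounded polynomial map. The operator $A$ is sectorial, its resolvent has an exponentially decaying kernel, and $\|e^{tA}\|_{Y\to X}\le Ct^{-1/2}e^{-c_1t}$.

A radial force is a gradient, so $q=(Q,0)$ is stationary. Put $\mathcal L=A+\mathcal N'(q)$, a relatively compact perturbation of $A$. Its kernel contains the translations $Za=(-a\cdot\nabla Q,0)$, $a\in\mathbb R^2$. We call the parameters *good* if the following two conditions hold.

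(G1) The only spectrum of $\mathcal L$ on the imaginary axis is $0$, with algebraic multiplicity two. We write its spectral projection as $Z\Phi$, with $\Phi:Y\to\mathbb R^2$.

(G2) The number $\beta=\alpha\,n\cdot\Phi\,\mathcal N'(q)(e^{ik\,n\cdot z},0)$ is not a real multiple of $k\alpha^2$.

The number $\beta$ is well defined because $e^{\kappa r}Q$ is bounded, with its derivatives. It does not depend on the unit vector $n$.

**Lemma 2.** *The good parameters $(\mu,g_m,Pr,c^2)$ form an open subset of full measure of $(0,\mu_0)\times(0,\infty)^3$.*

*Proof.* Both conditions are open, so by Fubini's theorem we may fix a value of $\mu$ not excluded in Lemma 1. Put $G=g_m/Pr$ and $s=c^2+\lambda/Pr$. If $\lambda\in i\mathbb R$ is an eigenvalue, the first component $v$ of an eigenfunction decays exponentially. Eliminating $U$ gives

$$(\mathcal L_0-\lambda+G\mathcal M(s))v=0,\qquad\mathcal M(s)v=\nabla Q\cdot(s-\Delta)^{-1}P(\Delta v\nabla Q+\Delta Q\nabla v).\tag{6}$$

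The operator $\mathcal M(s):H^4\to L^2$ is compact, is holomorphic for $\operatorname{Re}s>0$, and tends to zero as $s\to+\infty$. It preserves modes and vanishes in mode $0$.

*Eigenvalues $\lambda=i\omega\ne0$.* Fix $G$. Since $\mathcal L_0$ is self-adjoint, for each $\omega$ the operator in (6) is invertible for large $s$, hence off a discrete set of $s$. The pairs $(\omega,s)$ at which it is singular form a real-analytic set with discrete fibers over $\omega$. This set is a countable union of points and arcs. Its image under $(\omega,s)\mapsto(\operatorname{Re}s,\operatorname{Im}s/\omega)=(c^2,1/Pr)$ has measure zero.

*The eigenvalue $0$ in a mode $|m|\ge2$.* By analyticity it suffices to find one pair $(G,s)\in\mathbb R\times(0,\infty)$ at which the operator is invertible. If $\mathcal L_0$ is invertible, take $G=0$. Otherwise its kernel is spanned by one function $v$ with real profile. First-order perturbation in $G$ then succeeds unless $\langle\mathcal M(s)v,v\rangle=0$ for all $s$.

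Put $p=Q'$. The curls of $v\nabla Q$ and $\Delta v\nabla Q+\Delta Q\nabla v$ have profiles proportional to

$$F_1=pv/r,\qquad F_2=(p\Delta_mv-v\Delta_1p)/r .$$

So $\langle\mathcal M(s)v,v\rangle$ is a nonzero multiple of $\int_0^\infty\hat F_1\hat F_2\,\rho^{-1}(s+\rho^2)^{-1}d\rho$, where hats denote Hankel transforms of order $m$. If this Stieltjes transform vanishes identically, then $\hat F_1\hat F_2=0$. Both factors are analytic and $F_1\ne0$, so $F_2=0$.

But $rF_2=\mu\operatorname{Im}(\overline{\tilde p}\,\tilde v)$, and by (4)

$$\tilde v/\tilde p=\text{const}\cdot\Big(1+\frac{i(m^2-1)}{2kr}+O(r^{-2})\Big)$$

with a nonzero constant. This ratio cannot be real for all large $r$, a contradiction.

*Modes $\pm1$.* In these modes the Fredholm map $(w,a)\mapsto(\mathcal Lw-Za,\int w_\psi\nabla Q)$ is affine in $g_m$. By Lemma 1 it is invertible at $g_m=0$. It is therefore invertible off a discrete set of $g_m$, which gives the multiplicity in (G1), and $\Phi$ is meromorphic in $g_m$.

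At $g_m=0$ we have $\Phi w=-\|\partial_1Q\|^{-2}\int w_\psi\nabla Q$. Integration by parts and (5) then give $\beta=4i\mu k\alpha^2/\|\partial_1Q\|^2$. For real $g_m$, the function $\operatorname{Im}(\beta/k\alpha^2)$ is thus the restriction of a nonzero meromorphic function. This proves (G2) off a discrete set. ∎

**From spots to linkages.** Below, Lipschitz norms include the supremum norm, and products carry the maximum norm. We need a standard slow manifold statement [15] with constants independent of the dimension.

**Lemma 3.** *Consider $\dot x=a(x,w)$, $\dot w=\mathcal H(x)w+b(x,w)$, for $x$ in a box in $\mathbb R^n$ and $\|w\|_X\le1$. Assume that $\mathcal H(x)-A:X\to Y$ has Lipschitz norm at most $C$. Assume that each $\partial_t-\mathcal H(x)$ has a Green function with*

$$\|\mathcal G_x(t)\|_{Y\to X}\le C(1+|t|^{-1/2})e^{-2c_1|t|}.$$

*If $a$ and the $Y$-valued function $b$ have Lipschitz norms at most $\eta$, and $\eta$ is small in terms of $C$ and $c_1$, then there is a graph $w=w(x)$, of Lipschitz norm $O(\eta)$, which is invariant while $x$ stays in the box.*

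*Proof.* Extend the coefficients by retraction onto the box. Along a path with $|\dot x|\le\eta$, the kernels $\mathcal G_{x(t')}(t-t')$ and $\mathcal G_{x(t)}(t-t')$ give right and left inverses of $\partial_t-\mathcal H(x(t))$ up to $O(\eta)$. This holds in the supremum norm on $\mathbb R$, with or without the weight $e^{-c_1|t|}$. So there is a true inverse $\mathcal G[x]$, bounded in both norms.

The map $(x,w)\mapsto(x_0+\int_0^ta,\ \mathcal G[x]b)$ preserves the set $\{|\dot x|\le\eta,\ \|w\|\le C\eta\}$. In the weighted norm it has Lipschitz constant $O(\eta)$. Its fixed point, evaluated at $t=0$, defines $w(x_0)$. Uniqueness gives invariance, and also periodicity in any angular coordinate. ∎

The same proof applies when $X=Y$ is finite-dimensional and $A=0$.

A *linkage* is a finite graph with a compact set $\mathcal K$ of placements $y=(y_i)$ of its vertices in $\mathbb C$. We require that the bonds have length $1$, that all other distances exceed $1$, and that the bond lengths have independent differentials. We take $\mathcal K$ to be a coordinate box in the manifold of placements with unit bonds, and let $\Pi_y$ be the orthogonal projection onto its tangent space.

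A bond $b$ has ends $y_{b\pm}$ and direction $n_b=y_{b+}-y_{b-}$. Given real *tensions* $\tau_b$, define

$$\dot y=\Pi_yu(y),\qquad\overline{u_i}=\sum_{b\not\ni i}\tau_bn_b\big[(y_i-y_{b+})^{-2}-(y_i-y_{b-})^{-2}\big].\tag{7}$$

**Lemma 4.** *Let the parameters be good and put $\nu=e^{-\pi\kappa/k_r}$. Let $\tau_b=(-\nu)^{m_b}$ with integers $m_b$, and let $\delta_1>0$. There are $L_0,t_0>0$ such that, for $L\ge L_0$ and $N=\lfloor L/L_0\rfloor^2$, the following holds. There is a system on $\mathcal K^N$ within Lipschitz distance $\delta_1$ of $N$ uncoupled copies of (7). A continuous, locally injective map takes its trajectories to $L$-periodic solutions of (1), (2), with time multiplied by $t_0$.*

*Proof.* Let $R$ and $D$ be large, and put $L_0=DR$ and $\eta=R^{-1/2}e^{-\kappa R}$. Place spots at $x^j=o_j+Ry^j+O(1)$, where $y^j\in\mathcal K$ and the $o_j$ form a square lattice of spacing $L/\lfloor L/L_0\rfloor$. Regard this as a periodic configuration $(x_i)$ in the plane. A subscript $i$ denotes translation to $x_i$.

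All estimates are uniform in $N$ and $D$. The $O(\cdot)$ bounds in steps (a) and (b) also hold after two differentiations in $x$, since these only replace $Q$ and $\Phi$ by their derivatives. We call $O(\eta e^{-c_1R})$ negligible.

*(a) An invariant manifold.* Put $B=\mathcal N'(q)-Z\Phi$ and $\mathcal H=A+B$. By (G1), $\mathcal H$ has no imaginary spectrum, and $\Phi\mathcal H^{-1}=-\Phi$. Iterating $\Phi=-\Phi\mathcal N'(q)A^{-1}$ shows that $\Phi$ and its derivatives are bounded and exponentially localized. Let $|\cdot|_z$ be the appropriate Hölder norm on the unit disc about $z$. Then

$$|Bw|_z\le C(1+|z|)^{-3}\sup_{z'}e^{-c_1|z'|}|w|_{z'}.\tag{8}$$

Let $\mathcal H_x=A+\sum B_i$. For bounded $\lambda$ near the imaginary axis put

$$K_i=B_i(\lambda-A)^{-1},\qquad T_i=K_i+K_i(1-K_i)^{-1}K_i .$$

Both satisfy (8), centered at $x_i$. Therefore

$$\Big(1-\sum K_i\Big)\Big(1+\sum T_j\Big)=1-\sum_{i\ne j}K_iT_j=1+O(R^{-3}),$$

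and similarly in the other order. Large $\lambda$ are covered by sectoriality. So $\mathcal H_x$ has a uniformly bounded resolvent in a strip, and contour integration gives the Green function required in Lemma 3.

Seek a solution $q_x+w$, where $q_x=\sum q_i$, and impose $\dot x_i=\Phi_iw$. Equations (1), (3) become

$$\dot w=\mathcal H_xw+E+O(\eta\|w\|+\|w\|^2),\qquad E=\mathcal N(q_x)-\sum\mathcal N(q_i).$$

By (4), $E=O(\eta)$. Up to negligible terms, $E=\sum_bE_b$, where $E_b=\mathcal N(q_++q_-)-\mathcal N(q_+)-\mathcal N(q_-)$ and $\pm$ label the ends of $b$.

Substitute $w=-\mathcal H_x^{-1}E+\eta\tilde w$ and apply Lemma 3 to $(x,\tilde w)$, among periodic functions whose velocity has mean zero. As coordinates for $x$ use the bond lengths and $R$ times the coordinates of $\mathcal K$. We obtain an invariant manifold on which, in Lipschitz norm,

$$\dot x_i=-\Phi_i\mathcal H_x^{-1}E+O(\eta^2).$$

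Its parametrization by $x$ is locally injective, because $w$ has Lipschitz norm $O(\eta)$.

*(b) The velocity of a spot.* Let $w_b=-(A+B_++B_-)^{-1}E_b$ be the response of an isolated pair. Then $w_b=O(\eta)$ and $w_b=-A^{-1}(E_b+B_+w_b+B_-w_b)$. Its velocity component is

$$U_b=-Pr^{-1}(c^2-\Delta)^{-1}P\operatorname{div}(\sigma_b+\sigma_b'),\qquad\sigma_b=\nabla Q_+\otimes\nabla Q_-+\nabla Q_-\otimes\nabla Q_+ .$$

Here $\sigma_b'=O(\eta)$ is exponentially localized at the two ends.

Let $\ell$ be the length of the bond, and use elliptic coordinates $a\in\mathbb R$, $0<\varphi<\pi$:

$$\rho_\pm=|z-x_\pm|=\tfrac\ell2(\cosh a\mp\cos\varphi),\qquad dz=\rho_+\rho_-\,da\,d\varphi .$$

By (4),

$$|\sigma_b|\,dz\le C\ell\cosh a\;e^{-\kappa\ell\cosh a}\,da\,d\varphi.\tag{9}$$

Thus $\|\sigma_b\|_{L^1}=O(R\eta)$. At distance $d\ge R/4$ from the bond, $\sigma_b$ and the $\psi$ component of $w_b$ are $O(\eta e^{-c_1d})$, and $\nabla^lU_b=O(\eta Rd^{-3-l})$.

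Every spot outside $b$ is at distance at least $R/2$ from it. Within distance $R/4$ of $x_i$, the sum $W_i=\sum_{b\not\ni i}w_b$ is therefore a pure velocity field up to negligible terms. It has size $O(\eta R^{-2})$ and second derivatives $O(\eta R^{-4})$.

Put $w_i'=-\mathcal H_i^{-1}B_iW_i$. By (8), $|w_i'|_z\le C\eta R^{-2}(1+|z-x_i|)^{-3}$, and

$$\mathcal H_x\Big(\sum w_b+\sum w_i'\Big)+\sum E_b=\sum_{j\neq i}B_jw_i'=O(\eta R^{-5}).$$

The identity $\Phi\mathcal H^{-1}=-\Phi$ gives $\Phi_i(W_i+w_i')=\Phi_i\mathcal N'(q_i)W_i$.

Now expand $W_i$ about $x_i$. A constant velocity $U_0$ contributes $g_mU_0$, because $\mathcal N'(q)(0,U_0)=g_mZU_0$. The linear term contributes nothing, by inversion symmetry. Reflection symmetry gives $\Phi_\pm w_b=\pm f(\ell)n_b$ for a scalar function $f$. Hence

$$\dot x_i=\sum_{b\ni i}\pm f(\ell_b)n_b+g_m\sum_{b\not\ni i}U_b(x_i)+O(\eta R^{-4}).\tag{10}$$

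*(c) Force and tension of a bond.* The same identity gives $\Phi_+w_b=\Phi_+E_b+O(\eta R^{-3})$. Locally uniformly in $z$,

$$Q_-(x_++z)=\operatorname{Re}[\alpha H_0(k\ell)e^{ik\,n_b\cdot z}]+o(\eta).$$

The products of the two profiles and their derivatives are globally $O(\eta)$, and the kernel of $P\operatorname{div}$ has an integrable tail. Dominated convergence gives

$$f(\ell)=\operatorname{Re}[\beta H_0(k\ell)]+o(\eta),\qquad f'(\ell)=\operatorname{Re}[ik\beta H_0(k\ell)]+o(\eta).$$

Along the bond and away from its ends, $\sigma_b$ is asymptotic to

$$n_b\otimes n_b\operatorname{Re}\big[k^2\alpha^2H_0(k\rho_+)H_0(k\rho_-)-|k\alpha|^2H_0(k\rho_+)\overline{H_0(k\rho_-)}\big].$$

Integrate against a bounded function varying on the scale $R$. After scaling $a$ by $\ell^{-1/2}$, the bound (9) justifies passing to the limit. The second term carries the phase $e^{-ik_r\ell\cos\varphi}$ and contributes $o(R\eta)$ by the Riemann-Lebesgue lemma. In the first term,

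$$H_0(k\rho_+)H_0(k\rho_-)\,dz\sim\frac2{\pi ik}e^{ik\ell\cosh a}\,da\cdot\frac\ell2\sin\varphi\,d\varphi,\qquad\int_{\mathbb R}e^{ik\ell\cosh a}da=\pi iH_0(k\ell).$$

So $\sigma_b$ acts as $\tau(\ell)\,n_b\otimes n_b$ times arc length on the bond, where

$$\tau(\ell)=2\operatorname{Re}[k\alpha^2H_0(k\ell)].$$

The resulting force is $\tau(\ell)n_b(\delta_{x_+}-\delta_{x_-})$.

Since $\Delta P$ is a differential operator, the kernels of $(c^2-\Delta)^{-1}P$ and $c^{-2}P$ differ by an exponentially decaying term. Away from the origin, $P(n\delta_0)=\overline{n/z^2}/2\pi$. The stress $\sigma'_b$ contributes only $O(\eta d^{-3})$. Consequently

$$\overline{U_b(z)}=\frac{\tau(\ell)}{2\pi Pr\,c^2}\,n_b\big[(z-x_+)^{-2}-(z-x_-)^{-2}\big]+o(\eta Rd^{-3}).\tag{11}$$

Applying the argument to the differentiated kernel shows that the gradient of the error is $o(\eta Rd^{-4})$. By Euclidean covariance, (11) then holds in $C^1$ with respect to the scaled positions $y$, at fixed bond lengths.

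*(d) Fixing the bond lengths.* By (c), $f$ has simple zeros $\ell^{(m)}=\pi m/k_r+\text{const}+o(1)$. Both $f'(\ell^{(m)})$ and $\tau(\ell^{(m)})$ are asymptotic to nonzero multiples of $(-\nu)^mm^{-1/2}$. For $\tau$ this is exactly condition (G2).

Take $R=\ell^{(m)}$, with $m$ large and $\tau(R)>0$. Put

$$\ell_b=\ell^{(m+m_b)}+R^{-2}s_b,\qquad\upsilon=\frac{g_m\tau(R)}{2\pi Pr\,c^2}\asymp\eta .$$

Define $y^j$ as the nearest placement with unit bonds to $(x^j-o_j)/R$. Let $J$ be the Jacobian of the bond lengths, so that $\Pi_yJ^T=0$. For bounded $s$, equations (10) and (11) give, in each cluster,

$$\upsilon^{-1}\dot s=JJ^T\operatorname{diag}(f_b)\,s+Ju(y)+e_1,\qquad\upsilon^{-1}\dot y=R^{-3}\big(\Pi_yu(y)+e_2\big),$$

with constants $f_b\ne0$.

The errors $e_1,e_2$ are $o(1)+O(D^{-3})$ in Lipschitz norm in $(y,s)$. Indeed, the other clusters contribute $O(D^{-3})$ by (11). The remainder in (10), and the effect of $s$ on $U_b$, are $O(R^{-2})$ relative to the main term. They lose at most a factor $R$ on differentiation in $y$.

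The matrix $JJ^T\operatorname{diag}(f_b)$ is similar to an invertible symmetric matrix, so it is hyperbolic. Subtract from $s$ the value $-(JJ^T\operatorname{diag}(f_b))^{-1}Ju(y)$ and apply Lemma 3 again, in the time $\upsilon t$. This eliminates $s$. Large $D$ and $m$ give the claim, with $t_0=R^3/\upsilon$. ∎

**A chaotic linkage.** Equation (7) contains none of the parameters of the model. We now choose the tensions to realize a prescribed vector field, an idea familiar from other parabolic problems [16]. We quote two results.

- *Wilczak [12].* For some $c_0>0$, the Michelson equation $x'''+x'=c_0^2-x^2/2$ has homoclinic orbits to its equilibria $\pm\sqrt2c_0$.
- *Shilnikov [17].* Let a smooth flow in $\mathbb R^3$ have a homoclinic orbit to an equilibrium with eigenvalues $\lambda_u$ and $-\rho\pm i\omega$, where $0<\rho<\lambda_u$ and $\omega\ne0$. Then a sequence of single-round saddle periodic orbits converges to the loop, with periods tending to infinity, and any two consecutive ones lie in a common horseshoe.

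At $-\sqrt2c_0$ the Michelson equation has a saddle-focus with $\lambda_u=2\rho$, so both results apply. The averages of $x$ over the periodic orbits tend to $-\sqrt2c_0$. None of them equals this value, because $x^2$ has average $2c_0^2$ and $x$ is not constant. Hence *some horseshoe contains two periodic orbits with different averages of $x$*. This property persists under $C^1$-small perturbations.

Let $SE(2)$ be the group of rigid motions of the plane, and $\mathfrak{se}(2)$ the space of rigid velocity fields. Call a smooth pair $F:\mathbb R^3\to\mathbb R^3$, $V:\mathbb R^3\to\mathfrak{se}(2)$ *steerable* if it has the following properties. The field $F$ has saddle periodic orbits $\Gamma_0,\Gamma_1$, joined in both directions by transverse heteroclinic orbits. The averages $\bar V_0,\bar V_1$ of $V$ over them are nonzero rotations about different centers.

**Lemma 5.** *There are a steerable pair $(F,V)$ and a linkage, with coordinates $\theta\in\mathbb R^3$ near some $\theta^*$ and $\gamma\in SE(2)$, with the following property. For every small $\delta>0$ there are tensions for which (7), with $\theta=\theta^*+\delta\xi$, reads*

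$$\dot\xi=F(\xi)+O(\delta),\qquad\dot\gamma=\delta\,\gamma\big(V(\xi)+O(\delta)\big).$$

*The errors are bounded in $C^1$ on bounded sets.*

*Proof.* Take a rigid strip of triangles with vertices $j/2+i\frac{\sqrt3}2(j\bmod2)$, $|j|\le M$. Join two vertices when their indices differ by $1$ or $2$. At the vertices $-4,0,4$ attach three unit arms with directions $n_a=e^{i\theta_a}$ and free tips $y_a$. Choose distinct angles near $-\pi/2$ for which the three arm lines are not concurrent. The element $\gamma$ places this figure in the plane.

Each vertex is attached to the previous ones by one bond or by two nonparallel bonds, so the bond lengths are independent. All other distances exceed $1$. We work in the frame of the strip.

*Equations of motion.* Give the arms zero tension. Call the tensions in the strip *admissible* if $\sum_pu_p\cdot V(p)=0$ for all $V\in\mathfrak{se}(2)$, where $p$ runs over the strip. These are three linear conditions, independent of the angles.

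Write the flow at a tip as $u_a=(2M+1)r_an_a+t_an_a^\perp$. Then $r_a$ and $t_a$ depend only on $\theta_a$. A tangent vector moves the strip by $V$ and the tips by $V(y_a)+\dot\theta_an_a^\perp$. Minimizing its distance from $u$ gives

$$V=\sum_br_b\,\Xi_b,\qquad\dot\theta_a=t_a-\sum_bC_{ab}r_b,\qquad C_{ab}=n_a^\perp\cdot\Xi_b(y_a),\tag{12}$$

where $a,b$ now label the arms, and $\Xi_b\in\mathfrak{se}(2)$ is defined by

$$\sum_p\Xi_b(p)\cdot V(p)+\sum_a\big(n_a\cdot\Xi_b(y_a)\big)\big(n_a\cdot V(y_a)\big)=(2M+1)\,n_b\cdot V(y_b)\quad\text{for all }V.$$

The $\Xi_b$ form a basis, because the arm lines are neither parallel nor concurrent. The strip has $2M+1$ vertices, a bounded centroid and a moment of inertia of order $M^3$. So $\Xi_b$ tends to the translation $n_b$ as $M\to\infty$, and $C_{ab}\to\sin(\theta_b-\theta_a)$, uniformly in the angles.

*The target system.* First use this antisymmetric limit for $C$. Choose $\rho_a>0$ with $C_{ab}^2\rho_a\rho_b=\frac13$ for $a\ne b$. For small $\omega>0$ let $d=(0,\sqrt{1-\omega^2},-\sqrt{1-\omega^2})$, and consider

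$$\dot\xi_a=d_a\xi_a-\sum_bC_{ab}\rho_b\xi_b+\delta_{a1}\,\frac{\omega^3(c_0^2-\xi_1^2/2)}{\omega^2-2/3}.\tag{13}$$

The linear part has characteristic polynomial

$$\prod_a(\lambda-d_a)+\tfrac13\sum_a(\lambda-d_a)=\lambda^3+\omega^2\lambda,$$

and the cofactor of its first diagonal entry is $\lambda^2+\omega^2-\frac23$. These polynomials are coprime, so a linear change of variables puts (13) in companion form. In the time $\omega t$ it becomes

$$x'''+x'=c_0^2-\xi_1^2/2,\qquad\xi_1=x+\frac{\omega^2}{\omega^2-2/3}\,x''.$$

This is the usual scaling near a triple zero eigenvalue [18].

Fix $\omega$ small. Then (13) has a horseshoe containing two periodic orbits with different averages of $\xi_1$. This remains true with the actual matrix $C$, for a fixed large $M\ge42$ and all angles in a small open set. Let $F$ be the right side of (13).

By (12), this field is produced by $r_b=\rho_b\xi_b+k_b$ and suitable polynomials $t_a(\xi_a)$ of degree at most two. The constants $k_b$ are free, since they can be compensated in $t_a$. The two averages of $V=\sum r_b\Xi_b$ differ, and the $k_b$ add an arbitrary common element to them. For a generic choice both averages have nonzero rotation and they are not proportional. Then $(F,V)$ is steerable.

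*Realization.* The conjugate flow at the tips is given by $\sum_p\phi_p(z-p)^{-2}$, where $\phi_p=\sum\pm\tau n$ is the load exerted by the bonds at $p$. The map from tensions to loads is injective. The admissible loads therefore form a subspace of $\mathbb C^{2M+1}$ of real codimension at most six. We claim that, for some $\theta^*$ in our open set, admissible loads give this function arbitrary 2-jets at the three tips.

If the claim fails at some triple of angles, a nonzero real functional of the jets vanishes on all admissible loads. It has the form $\operatorname{Re}\sum_p\phi_p\chi(p)$. Here $\chi\neq0$ is rational, vanishes at infinity, and has poles only at the tips, of order at most four. The restriction of $\chi$ to the strip lies in a fixed real space of dimension at most six.

Suppose this happens for seven triples with 21 distinct tips. Then a nontrivial real combination of the seven functions $\chi$ vanishes on the strip. The combination is nonzero, since the poles are distinct, and it has fewer than 84 zeros. The strip has at least 85 vertices, which proves the claim.

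We can therefore prescribe the 2-jets of $r_a$ and $t_a$ at $\theta_a^*$. Choose them so that $\delta^{-1}r_a(\theta_a^*+\delta\xi_a)$ and $\delta^{-1}t_a(\theta_a^*+\delta\xi_a)$ have the polynomials above as their 2-jets. The tensions are $O(\delta^{-1})$, so the Taylor remainders are $O(\delta)$. Substitution in (12) completes the proof. ∎

**Holding the clusters in place.** Nothing pins a cluster, so over long times it could drift into its neighbors. Adapting the idea of [8], we spend most of its symbolic choices on steering and leave the rest free.

**Lemma 6.** *Let $(F,V)$ be steerable. There are a compact box $\mathcal K\subset\mathbb R^3\times SE(2)$, disjoint compact neighborhoods of $\Gamma_0$ and $\Gamma_1$, a number $\delta_0>0$, and times $T_\delta$ with the following property. Consider any system on $\mathcal K^N$ of the form*

$$\dot\xi_j=F(\xi_j)+e_j,\qquad\dot\gamma_j=\delta\gamma_j\big(V(\xi_j)+e_j'\big),$$

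*with $0<\delta<\delta_0$ and with $e,e'$ of Lipschitz norm at most $\delta_0$. For every array $\omega_{jn}\in\{0,1\}$, $1\le j\le N$, $n\ge1$, some forward orbit stays in $\mathcal K^N$ and has $\xi_j(nT_\delta)$ in the neighborhood of $\Gamma_{\omega_{jn}}$. None of the constants depends on $N$.*

*Proof.* Consider first $\gamma'=\gamma\bar V_{\sigma(t)}$, where the *program* $\sigma(t)\in\{0,1\}$ is piecewise constant. The two subgroups $\exp(t\bar V_\sigma)$ are circles and together generate $SE(2)$. Any point can therefore be led to the identity in positive time, and then kept on the circle $\exp(t\bar V_0)$.

Let $O$ be a compact neighborhood of that circle. By compactness there are finitely many programs, of a common duration $t_*$, such that each point of $O$ is carried by one of them into a fixed compact subset of the interior of $O$.

Let $\Lambda$ be the union of $\Gamma_0$, $\Gamma_1$ and the two connecting orbits. It is a compact hyperbolic set. Let $\mathcal K$ contain a neighborhood of the product of $\Lambda$ with all the programmed paths from $O$.

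*Adjusting an orbit.* For the unperturbed system $\dot\xi=F$, $\dot\gamma=0$, split the tangent space over $\Lambda$ into the unstable line and the center-stable space. The latter includes the flow direction and the $\gamma$ directions. In a suitable norm, some time-$t_1$ map expands the first by at least $4$ and has norm at most $1$ on the second. Extend the splitting continuously near $\Lambda$.

Take an orbit segment of $n$ steps of the perturbed time-$t_1$ map, with every $\xi_j$ close to $\Lambda$. Small deviations from it obey

$$(a_{l+1},b_{l+1})=(A_la_l,B_lb_l)+\text{remainder},\qquad\|A_l^{-1}\|\le\tfrac14,\quad\|B_l\|\le1 .$$

For small $\delta_0$, the remainder has a small Lipschitz constant in the maximum norm, uniformly in $N$.

Prescribe $b_0=0$ and a small $a_n$, and solve for $b$ forward and for $a$ backward. This is a contraction in the norm $\max_l2^{n-l}|(a_l,b_l)|$. It gives a new orbit with

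$$|(a_l,b_l)|\le C2^{l-n}|a_n|,\tag{14}$$

and $b_n$ is a function of $a_n$ with small Lipschitz constant.

*Appending a symbol.* Suppose that each $\xi_j$ ends within a small distance $\rho$ of $\Gamma_0\cup\Gamma_1$, and let symbols $\sigma_j$ be given. Within $2\rho$ of $\xi_j$, choose a point of $\Lambda$ whose orbit tends to $\Gamma_{\sigma_j}$. It can be taken on $\Gamma_{\sigma_j}$ or on a compact piece, depending only on $\rho$, of a connecting orbit.

The product of the unperturbed local center-stable manifolds of these points is a graph of $a_n$ over $b_n$ with small slope. By contraction it meets the graph found above, at some $|a_n|\le C\rho$. From this new endpoint, each unperturbed $\xi_j$ stays within $C\rho$ of $\Lambda$. After a time $T_0(\rho)$ it follows a solution on $\Gamma_{\sigma_j}$ to within $\rho/2$.

Fix a multiple $T\gg T_0$ of $t_1$. If $\delta_0$ is small, the perturbed orbit stays within $\rho/2$ of the unperturbed one for time $T$. So each $\xi_j$ ends within $\rho$ of $\Gamma_{\sigma_j}$, and the step can be repeated.

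By (14), all later adjustments together move any point of the orbit by at most $C\rho$, with $C$ independent of $\rho$ and $T$. The orbits therefore remain close to $\Lambda$ and converge to an infinite forward orbit. During a step with symbol $\sigma$, the average of $V(\xi_j)+e_j'$ is $\bar V_\sigma+O(\rho+T_0/T+\delta_0)$.

*Steering.* Group the steps into blocks of $\lfloor t_*/\delta T\rfloor+1$, and let $T_\delta$ be the duration of a block. Suppose that $\gamma_j\in O$ at the start of block $n$. In all steps but the last, let cluster $j$ follow the program assigned to $\gamma_j$, in the slow time $\delta t$. In the last step give it the symbol $\omega_{jn}$.

By Gronwall's inequality, $\gamma_j$ follows the programmed path up to $O(\rho+T_0/T+\delta_0T)$. Choose $\rho$ small, then $T$ large, then $\delta_0$ small. The orbit then stays in $\mathcal K^N$ and every $\gamma_j$ returns to $O$. Induction on $n$ completes the proof. ∎

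**Proof of (ii) and (iii).** Take the linkage of Lemma 5, and take $\mathcal K$ and $\delta_0$ from Lemma 6. Fix $\delta<\delta_0$ so small that the errors in Lemma 5 are below $\delta_0/2$ on $\mathcal K$. There are then a nonempty open set of tensions, including those of the arms, and a number $\delta_1>0$ such that Lemma 6 applies to every system within $\delta_1$ of $N$ copies of (7).

As $\mu\to0$ we have $\nu\uparrow1$, and the numbers $(-\nu)^m$, $m\in\mathbb Z$, become dense in every bounded interval. For all small $\mu$, the open set therefore contains tensions of the form $(-\nu)^{m_b}$. This condition does not involve $g_m$, $Pr$ or $c^2$. Together with Lemma 1 it determines $\epsilon_0$.

For good parameters apply Lemma 4. By Lemma 6, the points whose forward orbits stay in $\mathcal K^N$ form a compact set with entropy at least $N\log2/T_\delta$. The map of Lemma 4 is finite-to-one on this set, so it preserves entropy up to the change of time [19]. The entropy of the image is carried by its maximal invariant subset, which lies in the attractor. Hence

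$$h(L)\ge\frac{\log2}{t_0T_\delta}\,\lfloor L/L_0\rfloor^2 .$$

With Lemma 2 this proves (ii).

For (iii), let $g_2=0$ and substitute $\psi=\sqrt{\epsilon-1}+\tilde\psi$. Then $\tilde\psi$ satisfies (1), (2) with control parameter $3-2\epsilon=-\mu^2$ and quadratic coefficient $3\sqrt{(1+\mu^2)/2}$. This coefficient is analytic in $\mu$ and nonzero at $\mu=0$, so the same proof applies. ∎

The theorem can be compared with the conclusions drawn from simulation in [2]. Mean flow is necessary for chaos: at $g_m=0$ equation (1) is a gradient flow, every invariant measure is carried by equilibria, and $h(L)=0$. The entropy grows as the square of the aspect ratio. The non-Boussinesq term is not necessary, although in (iii) a uniform background takes over its role. A low Prandtl number is not necessary for extensive chaos to exist, since the theorem allows arbitrarily small $g_m/Pr$.

The lower bound does not cover the value $\epsilon=0.7$ or the circular cell used in [2]. Our chaotic sets are made of spots rather than spirals, they inherit the radial instability of the spot, and the entropy density that we obtain is very small. Whether the spiral state reached from random initial data persists for all time remains open.
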